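\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pf}[1]{\medskip\textsc{Proof of #1:}}

\begin{document}

\title[The critical quasigeostrophic equation on conical surfaces]
{Continuity and loss of continuity for the critical quasigeostrophic equation on conical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed surfaces with conical singularities on which all weak solutions of the critical surface quasigeostrophic equation are continuous for positive time: they are those with no cone angle larger than $4\pi$. Between $2\pi$ and $4\pi$ continuity holds although the velocity is supercritical. Beyond $4\pi$ the unforced equation forms a jump from smooth data in finite time. In particular, the theorem of Caffarelli and Vasseur fails for bounded measurable metrics.
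\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The critical surface quasigeostrophic equation
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0,\qquad u=\nabla^{\perp}\Lambda^{-1}\theta,\qquad \Lambda=(-\Delta)^{1/2},
\end{equation}
describes the temperature at the boundary of a rotating stratified fluid. Its inviscid version was proposed in \cite{CMT} as a two-dimensional model for singularity formation, and weak solutions were built in \cite{R}. In \eqref{sqg} transport and dissipation scale in the same way. In flat space dissipation wins, as Kiselev, Nazarov and Volberg \cite{KNV} and Caffarelli and Vasseur \cite{CV} proved; see \cite{KN,CVi,Cas} for later proofs. The theorem of \cite{CV} says that weak solutions with $L^2$ data become H\"older continuous. Its proof follows De Giorgi's method and uses only that $u$ is divergence free and lies in $BMO$.

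Alonso-Or\'an, C\'ordoba and Mart\'inez \cite{AOCM} studied how this depends on the geometry, with curved surfaces and inhomogeneous media in mind. They obtained H\"older continuity on compact manifolds when the drift is bounded, and a logarithmic modulus of continuity for \eqref{sqg} on the round sphere, from which they derived global regularity there \cite{AOCM2}. Smooth planar domains are treated in \cite{CI,SV,CIN}. In all these works the geometry is smooth and the velocity remains critical. De Giorgi's method, however, was made for rough coefficients. It is natural to ask whether continuity survives in a rough medium, or whether the geometry can cause a singularity.

We answer this question for \emph{conical surfaces} in the sense of \cite{T}. These are closed connected Riemann surfaces $M$ with a conformal metric $g$ that is smooth outside a finite set $P$ of \emph{vertices}. Near a vertex, in a holomorphic coordinate $w$,
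\[g=\lambda^2|dw|^2,\qquad \lambda=|w|^{b}e^{\varphi},\qquad b>-1,\quad b\neq0,\]
with $\varphi$ smooth and $\varphi(0)=0$. The cone angle is $2\pi(1+b)$. Every closed oriented polyhedral surface is an example. We let $\Delta$ be the Friedrichs Laplacian and $H^{1/2}$ the domain of $\Lambda^{1/2}$. A \emph{weak solution} is a function that lies in $L^\infty(0,T;L^2)\cap L^2(0,T;H^{1/2})$ for all $T$, is weakly continuous in $L^2$, and solves \eqref{sqg} in the sense of distributions on $M\setminus P$. We assume no energy inequality and no condition at the vertices.

\begin{theorem}\label{I}
Suppose that no cone angle of $M$ exceeds $4\pi$. Then every weak solution of \eqref{sqg} with $\theta_0\in L^2(M)$ is continuous on $M\times(0,\infty)$. For $t\geq t_0>0$ and $d(x,y)\le 1/2$,
\[|\theta(x,t)-\theta(y,t)|\leq
\begin{cases}C\,d(x,y)^{\gamma}&\text{if all angles are smaller than $4\pi$,}\\
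C\,|\log d(x,y)|^{-\gamma}&\text{in general,}\end{cases}\]
where $C$ and $\gamma>0$ depend only on $M$, $t_0$ and $\|\theta_0\|_{L^2}$.
\end{theorem}

The set $P$ may be empty, but the substance of the theorem lies in the angles above $2\pi$. There the velocity typically blows up like a negative power of the distance to the vertex, so it is supercritical. For general drifts of that size the linear equation does lose continuity, as Silvestre, Vicol and Zlato\v s showed \cite{SVZ}. Theorem \ref{I} therefore depends on the coupling between $u$ and $\theta$. Our second result shows that it cannot be improved.

\begin{theorem}\label{II}
Suppose that the angle at some vertex $p$ exceeds $4\pi$.
\begin{enumerate}
\item[(a)] There are $\theta_0\in C_c^\infty(M\setminus P)$, times $0<T_1<T$ and a weak solution with datum $\theta_0$ that is continuous on $M\times[0,T_1]$ and has a jump at $p$ at time $T$. That is, for some $\delta>0$, we have $\theta(\cdot,T)\geq\delta$ on one sector with tip $p$ and $\theta(\cdot,T)\leq-\delta$ on another.
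\item[(b)] Suppose in addition that $M$ has an orientation reversing isometric involution fixing $p$. Then there is an odd $\theta_0\in C_c^\infty(M\setminus P)$ such that every odd weak solution whose datum is close enough to $\theta_0$ in $L^\infty$ has a jump at $p$ at some positive time.
\end{enumerate}
\end{theorem}

Thus all weak solutions on $M$ are continuous if and only if no point carries more than $2\pi$ of negative curvature. On a translation surface this means that all zeros of the abelian differential are simple. In genus two, continuity holds on the regular decagon with opposite sides identified, and fails on the regular octagon. Moreover, a conical metric is uniformly elliptic in polar coordinates. So there is a bounded measurable metric on $\mathbb S^2$, smooth except at one point, for which the theorem of Caffarelli and Vasseur is false.

To our knowledge Theorem \ref{II} gives the first singularity from smooth data for the unforced critical equation. The jump is produced by a saddle, as in the prescribed drifts of \cite{SVZ}; here the solution has to generate the saddle and carry it to the vertex. For the Euler equation, which has no dissipation, cusps and corners of the boundary have related effects \cite{KZ,IMY,LZ}. We do not prove uniqueness of weak solutions, which is why (a) concerns one solution and (b) the odd ones. Nor do our results bear on supercritical dissipation in smooth geometry.

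\section{\textbf{Scheme of the proof}}\label{scheme}

We begin with an informal outline. Put $\psi=\Lambda^{-1}\theta$ and, in a holomorphic chart, $G=2\partial_w\psi$. Then $u$ has coordinate expression $i\bar G/\lambda^2$ and length $|G|/\lambda$. In \S\ref{velocity} we show that near a vertex
\[G=c_0(t)+c_1(t)w+\dots+(\text{a remainder of size }|w|^b).\]
The remainder is a critical drift. The term $c_kw^k$ is supercritical exactly when $k<b$.

The term $c_0$ is a stream that passes through the vertex. If $c_0$ is small, the drift is critical on a long range of scales. If it is not small, its direction is nearly constant in time, and all the fluid close to the vertex has come along one trajectory. At time $s$ in the past the strain on that trajectory is $\frac{b}{1+2b}\cdot\frac1s$, which is weak enough for diffusion to act. The term $c_1w$ is a saddle, and it is supercritical when $b>1$. At an instant when $c_0$ vanishes, the saddle sits at the vertex and brings in fluid from two opposite sides faster than diffusion can mix it.

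The linear theory is in \S\ref{infbound}. In \S\ref{decay} we prove one oscillation estimate that covers all the regimes. Theorems \ref{I} and \ref{II} are proved in \S\ref{holder} and \S\ref{jump}.

\medskip
\textit{Conventions.} Constants implicit in $\lesssim$ and $\asymp$ may depend on $M$, on fixed exponents and on a bound for $|\theta|$, but not on the scales. Suprema and oscillations are essential ones. Integrals and $L^q$ norms refer to the area of $g$ unless $dxdy$ is written. We fix a finite holomorphic atlas in which each vertex is the origin of a chart, and put $b=0$ in charts without a vertex. We write $B_R(x)$ for geodesic balls, $D(w_0,h)$ for coordinate discs, $D_h=D(0,h)$ and $a=1/(1+b)$. The function $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

In the polar coordinates $(|w|^{1+b},\arg w)$ the metric is comparable to the Euclidean one. Hence $M$ is bi-Lipschitz to a smooth closed surface. Balls have area $\asymp R^2$, and $C^\infty_c(M\setminus P)$ is dense in $H^1$. By \cite{SC}, there is $\delta_0>0$ such that for $t\le1$ the heat kernel satisfies
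\begin{equation}\label{heat}
\begin{gathered}
t^{-1}e^{-Cd(x,y)^2/t}\lesssim e^{t\Delta}(x,y)\lesssim t^{-1}e^{-cd(x,y)^2/t},\\
|e^{t\Delta}(x,y)-e^{t\Delta}(x,y')|\lesssim \big(d(y,y')/\sqrt t\big)^{\delta_0}t^{-1}e^{-cd(x,y)^2/t}\quad\text{if }d(y,y')\le\sqrt t.
\end{gathered}
\end{equation}
From $\Lambda f=(4\pi)^{-1/2}\int_0^\infty(f-e^{t\Delta}f)t^{-3/2}dt$ we obtain
\[\cE(f_1,f_2):=\int\Lambda^{1/2}f_1\,\Lambda^{1/2}f_2=\frac12\iint K(x,y)(f_1(x)-f_1(y))(f_2(x)-f_2(y)),\]
with $K\asymp d^{-3}$. In particular $H^{1/2}\subset L^4$. We let $\Lambda^{-1}$ vanish on constants, so that $\|\nabla\Lambda^{-1}f\|_2\le\|f\|_2$. Also $\|\Lambda f\|_2=\|\nabla f\|_2$.

\begin{lemma}\label{lam}
Let $f\in H^1\cap L^\infty$.
\begin{enumerate}
\item[(i)] For $2<q\le\infty$ we have $\|\Lambda f\|_q\lesssim\|f\|_\infty^{1/2}\|\Delta f\|_{q/2}^{1/2}$.
\item[(ii)] If $|\Delta f|\le r^{-2}$ and $|f(x)-f(y)|\le(d(x,y)/r)^{1/2}$, then $|\Lambda f|\lesssim 1/r$.
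\end{enumerate}
\end{lemma}

\pf{Lemma \ref{lam}} We have $|f-e^{t\Delta}f|\le\min\{tf^*,2\|f\|_\infty\}$, where $f^*=\sup_se^{s\Delta}|\Delta f|$. Thus $|\Lambda f|\lesssim(f^*\|f\|_\infty)^{1/2}$, and the maximal theorem gives (i). For (ii), use $|f-e^{t\Delta}f|\lesssim\min\{t/r^2,(\sqrt t/r)^{1/2}\}$. \qed

\section{\textbf{The linear equation and the $L^\infty$ bound}}\label{infbound}

Call a drift $u=\nabla^\perp\psi$ \emph{admissible} if, on bounded time intervals, $\psi\in L^\infty_tH^1$ and $u\in L^2_tH^{1/2}_{\rm loc}(M\setminus P)$. Put $\cL=\partial_t+u\cdot\nabla+\Lambda$. Solutions of $\cL f=0$ are understood in the class used for weak solutions. Bounded solutions may be tested against $H^1$ functions, by density.

\begin{proposition}\label{linear}
Let $u$ be admissible. For each datum $f(s)\in L^2$ there is a unique solution $f(t)=S_{s,t}f(s)$ of $\cL f=0$, and it obeys the energy inequality. The operators $S_{s,t}$ preserve positivity, constants and integrals. With a constant independent of $u$,
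\begin{equation}\label{nash}
\|S_{s,t}f\|_\infty\lesssim(t-s)^{-2/q}\|f\|_q,\qquad 0<t-s\le1,\quad 1\le q\le\infty.
\end{equation}
If $V\in L^\infty_tH^1$ and $\partial_tV$ is bounded, then
\begin{equation}\label{duhamel}
S_{s,t}V(s)=V(t)-\int_s^tS_{\tau,t}\,\cL V(\tau)\,d\tau.
\end{equation}
If $f$ is a solution and $\beta\in C^2$ is bounded together with $\beta'$ and $\beta''$, then
\begin{equation}\label{chain}
\beta(f(t))=S_{s,t}\beta(f(s))-\int_s^tS_{\tau,t}D_\beta(\tau)\,d\tau,
\end{equation}
where $D_\beta(x)=\int K(x,y)\big[\beta(f(y))-\beta(f(x))-\beta'(f(x))(f(y)-f(x))\big]dy$.
\end{proposition}

\pf{Proposition \ref{linear}} Suppose first that $u$ is bounded. The form $\int f_2\,u\cdot\nabla f_1$ is antisymmetric and bounded on $H^1\times L^2$, hence on $H^{1/2}\times H^{1/2}$ by interpolation. Lions' theorem then solves both $\cL f=0$ and the backward equation
\begin{equation}\label{dual}
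-\partial_\tau m-u\cdot\nabla m+\Lambda m=0.
\end{equation}
Testing with $f$ and $(f-k)_+$ gives the energy inequality and the maximum principle. By duality both evolutions contract $L^1$. Since $\|f\|_2^3\lesssim\|f\|_1(\cE(f,f)+\|f\|_2^2)$, Nash's argument \cite{N} gives \eqref{nash}. None of these bounds involves $u$. For general $u$, approximate $\psi$ in $L^2_tH^1$ by functions with bounded gradient and take weak limits. This yields solutions of both equations with the same bounds.

Now let $f$ be any solution and $m$ any bounded solution of \eqref{dual}. We claim that
\begin{equation}\label{pairing}
\int\beta(f)\,m\,\Big|_s^t=-\int_s^t\!\!\int mD_\beta .
\end{equation}
We use the commutator argument of \cite{DL,CET}. In area preserving coordinates on a small open subset of $M\setminus P$, the mollification $f_\epsilon=\eta_\epsilon*f$ solves $\partial_tf_\epsilon+u\cdot\nabla f_\epsilon=-(\Lambda f)_\epsilon+r_\epsilon$, where
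\[r_\epsilon(x)=\int\nabla\eta_\epsilon(y)\cdot(u(x)-u(x-y))\,(f(x-y)-f(x))\,dy.\]
Both $u$ and $f$ lie in $L^2_tH^{1/2}_{\rm loc}$, so $r_\epsilon\to0$ in $L^1_tL^1_{\rm loc}$. Test \eqref{dual} with $\beta(f_\epsilon)\phi$, where $\phi$ is a cutoff. The functions $\beta'(f_\epsilon)m\phi$ and $\beta(f_\epsilon)\phi$ converge weakly in $L^2_tH^{1/2}$, and $(\Lambda f)_\epsilon$ converges strongly in $L^2_tH^{-1/2}_{\rm loc}$. With a partition of unity we get, for all $\phi\in C_c^\infty(M\setminus P)$,
\[\int\beta(f)m\phi\,\Big|_s^t=\int_s^t\Big(\int\beta(f)m\,u\cdot\nabla\phi+\cE(m,\beta(f)\phi)-\cE(f,\beta'(f)m\phi)\Big).\]
Let $\phi\to1$ boundedly and in $H^1$. The first term on the right disappears. The other two tend to $\cE(m,\beta(f))-\cE(f,\beta'(f)m)=-\int mD_\beta$, which proves \eqref{pairing}.

Take $\beta(z)=L\arctan(z/L)$ and let $L\to\infty$. Since $\int|D_\beta|\lesssim\|\beta''\|_\infty\cE(f,f)$, the integral $\int fm$ is constant in time. Hence both problems have unique solutions, and their solution operators are adjoint. Now \eqref{pairing} is \eqref{chain}, and \eqref{duhamel} is \eqref{dual} tested with $V$. \qed

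\medskip
By \eqref{nash}, for almost every $x$ the map $f\mapsto S_{s,t}f(x)$ is integration against a probability density. It describes where the fluid found at $(x,t)$ was at time $s$.

The velocity of a weak solution $\theta$ is admissible. Indeed, away from $P$ the gradient maps the domain of $\Lambda$ to $L^2$ and that of $\Lambda^2$ to $H^1_{\rm loc}$, so it maps that of $\Lambda^{3/2}$ to $H^{1/2}_{\rm loc}$. Therefore $\theta(t)=S_{s,t}\theta(s)$, and
\begin{equation}\label{sup}
\|\theta(t)\|_\infty\le\|\theta_0\|_\infty,\qquad \|\theta(t)\|_\infty\lesssim\min\{t,1\}^{-1}\|\theta_0\|_2.
\end{equation}

\section{\textbf{The velocity near a vertex}}\label{velocity}

Let $f$ be bounded and $G=2\partial_w\Lambda^{-1}f$. For a small disc $D=D(w_0,h)$ put $\lambda_D=(|w_0|+h)^b$ and $r_D=h\lambda_D$. The diameter of $D$, its distance to $M\setminus2D$ and the square root of its area are all $\asymp r_D$.

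\begin{lemma}\label{holo}
There is a holomorphic function $H$ on $D$ with
\[\|G-H\|_{L^2(D,dxdy)}\lesssim\sum_{R=2^jr_D,\ j\ge0}(r_D/R)^2\|f\|_{L^2(B_R(w_0))}.\]
In particular, the root mean square of $G-H$ over $D$ is $\lesssim\lambda_D\|f\|_\infty$.
\end{lemma}

\pf{Lemma \ref{holo}} Write $f=f_1+f_2$ with $f_1=f1_{2D}$. Then $\|\nabla\Lambda^{-1}f_1\|_2\le\|f_1\|_2$. For $\phi\in H^1_0(D)$,
\[\Big|\int\nabla\Lambda^{-1}f_2\cdot\nabla\phi\Big|=\Big|\iint K(x,y)\phi(x)f_2(y)\Big|\lesssim\|\phi\|_1\sum_RR^{-2}\|f\|_{L^2(B_R)},\]
and $\|\phi\|_1\lesssim r_D^2\|\nabla\phi\|_2$ by Poincar\'e's inequality. This bounds the Dirichlet integral of the difference between $\Lambda^{-1}f_2$ and its harmonic replacement in $D$. Harmonicity and the Dirichlet integral are conformally invariant, so the lemma follows. \qed

\begin{lemma}\label{expansion}
Let $|f|\le1$. On compact subsets of $M\setminus P$, the $BMO$ norm of $G$ and its $L^q$ norms, $q<\infty$, are bounded. At a vertex $p$, for all small $h$,
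\[G=H_h+E_h,\qquad H_h(w)=\sum_{0\le k<b}c_kw^k+c_b^hw^b,\]
where the last term occurs only if $b$ is an integer, and the following hold.
\begin{enumerate}
\item[(i)] We have $|c_b^h|\lesssim\log(1/h)$. For $k<b$ the coefficient $c_k=c_k[f]$ is linear in $f$ and continuous under bounded weak$^*$ convergence. With a sum over dyadic $R\lesssim1$,
\begin{equation}\label{ck}
|c_k[f]|\lesssim\sum_RR^{-(k+1)a}\|f\|_{L^2(B_R(p))}\lesssim\|f\|_\infty^{(k+1)a}\|f\|_2^{1-(k+1)a}.
\end{equation}
\item[(ii)] On the annulus $h/4\le|w|\le h$, the mean of $|E_h|$ and the $BMO$ norm of $E_h$ are $\lesssim h^b$. For every $q<\infty$, we have $\|E_h/\lambda\|_{L^q(D_h)}\lesssim r^{2/q}$, where $r=h^{1+b}$.
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{expansion}} We use Campanato's iteration \cite{Cam}. Let $e_n(h)$ be the root mean square distance, on $D(w_0,h)$, from $G$ to the complex polynomials of degree less than $n$. Lemma \ref{holo} and Taylor's formula for holomorphic functions give
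\begin{equation}\label{camp}
e_n(\tau h)\le C\tau^ne_n(h)+C\tau^{-1}\lambda_{D(w_0,h)},\qquad0<\tau\le1/2.
\end{equation}
Away from the vertices, iteration with $n=1$ gives the $BMO$ bound, and the John--Nirenberg inequality gives the $L^q$ bounds. At $w_0=0$, with $n=\lfloor b\rfloor+1$, it gives $e_n(h)\lesssim h^b$. Define
\[c_k^h=\int G\,\bar w^k\chi(|w|/h)\,dxdy\Big/\int|w|^{2k}\chi(|w|/h)\,dxdy.\]
For holomorphic $G$ this is the $k$th Taylor coefficient, whatever $h$ is. Hence, for $h/2\le h'\le h$,
\[|c_k^h-c_k^{h'}|\lesssim h^{-k-1}\inf_H\|G-H\|_{L^2(D_{2h},dxdy)}\lesssim h^{b-k}.\]
So $|c_b^h|\lesssim\log(1/h)$, and for $k<b$ the limit $c_k$ exists, with
\begin{equation}\label{ckh}
|c_k^h-c_k|\lesssim h^{b-k}.
\end{equation}
This gives the weak$^*$ continuity. Inserting the first bound of Lemma \ref{holo} and summing over dyadic $h$ gives \eqref{ck}, because $0<(k+1)a<1$.

The coefficients of the best polynomial on $D_{2h}$ differ from $c_k^h$ by $O(h^{b-k})$. Therefore the root mean square of $E_h$ on $D_{2h}$ is $\lesssim h^b$. Since $H_h$ is holomorphic, \eqref{camp} also holds for $E_h$. Iterating it with $n=1$, on discs of radius at most $h/16$ centred in the annulus, gives the $BMO$ bound. For $h'<h$ we have $|H_h-H_{h'}|\lesssim h'^b(1+\log(h/h'))$ on $D_{h'}$. The $L^q$ bound follows from the John--Nirenberg inequality, summed over dyadic annuli. \qed

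\medskip
For $b<0$ we have $H_h=0$. For $b>0$ put
\[\fm(h)=h^b\ \text{ if }b<1,\qquad\fm(h)=h\log(1/h)\ \text{ if }b=1,\qquad\fm(h)=h\ \text{ if }b>1.\]
Then $h^{-b}\fm(h)\gtrsim1$ is nonincreasing, and
\begin{equation}\label{H}
|H_h-c_0|+h|H_h'|\lesssim\fm(h)\quad\text{on }D_h.
\end{equation}
For a weak solution we write $c_k(t)=c_k[\theta(t)]$. The next lemma is where the nonlinear coupling is used: the supercritical part of the drift cannot change quickly.

\begin{lemma}\label{time}
Let $b>0$.
\begin{enumerate}
\item[(i)] If $f$ is a bounded solution of $\cL f=0$ and $k<b$, then $c_k[f(t)]$ is H\"older continuous in $t$. The bounds depend only on $M$, $\|f\|_\infty$ and $\|u\|_{L^\infty_tL^2}$.
\item[(ii)] If $\theta$ is a bounded weak solution, $h$ is small and $|t-t'|\le r=h^{1+b}$, then
\[|c_0(t)|\lesssim|c_0(t')|+h^b+r^{-1}|t-t'|\,\fm(h).\]
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{time}} Integration by parts gives $c_k^h=h^{-k-1}r^{-2}\int f\phi$, with $\phi=\Lambda^{-1}\sigma$. Here $\sigma$ has mean zero, is supported in $D_{2h}$, and $|\sigma|\lesssim1$. Thus
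\begin{equation}\label{dck}
\frac{d}{dt}c_k^h=h^{-k-1}r^{-2}\int f\,(u\cdot\nabla\phi-\sigma).
\end{equation}
As $\|\nabla\phi\|_2\le\|\sigma\|_2\lesssim r$, this is $O(h^{-k-1}r^{-1})$. Combining it with \eqref{ckh}, for $h$ a small power of $|t-t'|$, proves (i).

For (ii) we need the decay of $\phi$. Let $d(x,p)\asymp R\ge Cr$. By \eqref{heat} and the cancellation of $\sigma$,
\[|e^{s\Delta}\sigma(x)|\lesssim r^2(r/\sqrt s)^{\delta_0}s^{-1}e^{-cR^2/s}\qquad(s\le1).\]
For $s\geq1$ the spectral gap gives the bound $r^{2+\delta_0}e^{-cs}$. Integrate against $s^{-1/2}$ and $s^{-3/2}$. Since $-\Delta\phi=\Lambda\sigma$, we find $|\phi|+R^2|\Delta\phi|\lesssim r^{2+\delta_0}R^{-1-\delta_0}$. By Caccioppoli's inequality the same quantity bounds $\|\nabla\phi\|_{L^2(B_{2R}\setminus B_R)}$. On the other hand, Lemma \ref{expansion} and \eqref{H} give
\[\|u\|_{L^2(B_R(p))}\lesssim R\,h^{-b}(|c_0|+\fm(h))\qquad\text{for all }R\ge r.\]
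Summing over dyadic $R$ in \eqref{dck} and using \eqref{ckh}, we get $|\frac d{dt}c_0^h|\lesssim r^{-1}(|c_0^h|+\fm(h))$. Gronwall's lemma and \eqref{ckh} finish the proof. \qed

\section{\textbf{Oscillation decay}}\label{decay}

As in \cite{CV}, we compare values of the solution in cylinders that follow the flow. As in \cite{KN}, we argue by duality. The gain comes from the long jumps of $\Lambda$, a familiar device for nonlocal equations (cf.\ \cite{Sil,CZ}), and it is iterated as in the proof of Harris' theorem in \cite{HM}.

Fix a time $t_*$, radii $0<r_-<r_+\le1$ and $\nu\in(0,1/4]$. For $r_-\le r\le r_+$ put
\[\Gamma(r)=(r_+/r)^\nu,\qquad \bar R(r)=r\,\Gamma(r)^2,\qquad t(r)=t_*-\int_{r_-}^r\frac{dr'}{A(r')},\]
where either $A\equiv1$ or $A(r)=\log(er_+/r)$. A \emph{gauge} is a Lipschitz function $\rho\ge0$ on $M\times[r_-,r_+]$, with $|\nabla\rho|\lesssim1$, that has the following properties. Here $U_r=\{r\le\rho(\cdot,r)\le4\bar R(r)\}$ and $r\le R\le4\bar R(r)$.
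\begin{enumerate}
\item[(G1)] The set $\{\rho(\cdot,r)\le R\}$ has diameter $\lesssim R$ and area $\gtrsim R^2$. On $U_r$ the function $\rho$ is smooth in $x$ and $|\Delta\rho|\lesssim1/\rho$.
\item[(G2)] On $U_r$, with $u$ evaluated at time $t(r)$,
\[\partial_r\rho-\frac{u\cdot\nabla\rho}{A}\le\frac{\rho}{2r}+C+\frac kA,\qquad\text{where }k\geq0,\quad\int_{U_r\cap\{\rho\le R\}}k^6\lesssim R^2(R/r)^{1/2}.\]
\end{enumerate}

\begin{proposition}\label{osc}
Let $\cL\theta=0$ and $|\theta|\le1$ on $[t(r_+),t_*]$, and let $\rho$ be a gauge. Then for $r_-\le R'\le\bar R(r_-)$,
\[\osc_{\{\rho(\cdot,r_-)\le R'\}}\theta(\cdot,t_*)\lesssim\omega\big(R'/\bar R(r_-)\big).\]
Here $\omega(\eta)=\eta^\gamma$ if $A\equiv1$, and $\omega(\eta)=(\log(e/\eta))^{-\gamma}$ otherwise. The constant and $\gamma>0$ depend only on $M$, $\nu$ and the constants of the gauge.
\end{proposition}

\pf{Proposition \ref{osc}} \textit{Step 1: a barrier.} Let $F$ be smooth and nondecreasing, with $F=1$ on $[0,1]$ and $F(z)=\sqrt z$ for $z\ge2$. Let $\Theta$ be smooth, concave and nondecreasing, with $\Theta(z)=z$ on $[0,1]$ and $\Theta$ constant on $[2,\infty)$. Define
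\[V(x,r)=\Gamma\,\Theta\big(F(\rho/r)/\Gamma\big).\]
Then $1\le\min\{F,\Gamma\}\le V\le F$, and $V$ is locally constant in $x$ outside $U_r$. By (G1) and Lemma \ref{lam}(ii), $|\Lambda V|\lesssim1/r$.

Let $\mathcal D=\partial_r-A^{-1}(u\cdot\nabla+\Lambda)$, which is $-A^{-1}\cL$ in the variable $r$. Use (G2), the bound $zF'(z)\ge F(z)/2-C$, and $\Gamma'=-\nu\Gamma/r$. They give
\[\mathcal DV\le-\frac{\Theta'F}{4r}-\frac\nu r\big(V-\Theta'F\big)+\frac Cr+\frac{F'k\,1_{U_r}}{rA}\le-\frac{\nu V}r+\frac Cr+\frac{F'k\,1_{U_r}}{rA}.\]
Summing the bound in (G2) over dyadic $R$ shows that $\|F'k1_{U_r}\|_6\lesssim r^{1/3}$. Apply \eqref{duhamel} to $r^\nu V$, and \eqref{nash} with $q=6$. For $r\le r'\le er$ the last term contributes at most a multiple of
\[\frac{1}{rA}\int_r^{er}\Big(\frac{A}{r''-r}\Big)^{1/3}r^{1/3}dr''\lesssim1.\]
Hence there is a constant $K_0\geq1$ such that
\begin{equation}\label{lyap}
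S_{t(r'),t(r)}V(\cdot,r')\le(r/r')^\nu V(\cdot,r)+K_0,\qquad r\le r'\le er.
\end{equation}

\textit{Step 2: a lower bound.} Put $\lambda_0=e^{-\nu}$, $L=4K_0/(1-\lambda_0)$ and $L'=2(L+K_0)$. Suppose that $\Gamma(er)>L'$. We claim that there is a probability measure $I$, depending on $r$, such that for all bounded $f\ge0$
\begin{equation}\label{minor}
S_{t(er),t(r)}f\ge\frac{c}{A(r)}\int f\,dI\qquad\text{on }\{V(\cdot,r)\le L\}.
\end{equation}
For $\tau=t(r')$ with $r\le r'\le er$, let $B_\tau=\{\rho(\cdot,r')\le L'^2r'\}$. This set contains $\{V(\cdot,r')\le L'\}$. If $V(x,r)\le L$, then \eqref{lyap} and Chebyshev's inequality give $S_{\tau,t(r)}1_{B_\tau}(x)\ge1/2$. Let $f(\tau)=S_{t(er),\tau}f$. Define $\int f\,dI$ as the average over $\tau\in[t(er),t(r)]$ of the mean of $f(\tau)$ on $B_\tau$, and call this number $6\ell$. We may assume $\ell>0$.

If $f(x,t(r))>\ell/4$, then \eqref{minor} holds at $x$. Otherwise $S_{\tau,t(r)}1_{\{f(\tau)>\ell\}}(x)\le1/4$, and so
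\[S_{\tau,t(r)}1_{B_\tau\cap\{f(\tau)\le\ell\}}(x)\ge1/4.\]
Take $\beta(z)=\ell/(\ell+z)$ for $z\geq0$. Then
\[\beta(z')-\beta(z)-\beta'(z)(z'-z)=\frac{\ell(z'-z)^2}{(\ell+z)^2(\ell+z')}\ge\frac{(z'-3\ell)_+}{8\ell}\,1_{z\le\ell}.\]
By (G1), on $B_\tau\cap\{f(\tau)\le\ell\}$ the function $D_\beta$ is at least $c(\ell r)^{-1}$ times the mean of $(f(\tau)-3\ell)_+$ on $B_\tau$. Since $t(r)-t(er)\asymp r/A$, formula \eqref{chain} yields
\[\frac{f(x,t(r))}{\ell}\ge1-\beta(f(x,t(r)))\ge\int_{t(er)}^{t(r)}S_{\tau,t(r)}D_\beta(x)\,d\tau\gtrsim\frac1{\ell r}\cdot\frac rA\cdot3\ell.\]
This proves \eqref{minor}.

\textit{Step 3: iteration.} Let $r_j=e^jr_-$, and let $N$ be the largest index with $\Gamma(r_N)>L'$. If there is none, then $\bar R(r_-)\lesssim r_-$ and there is nothing to prove. Put $\theta_j=\theta(\cdot,t(r_j))$, $W_j(x,y)=V(x,r_j)+V(y,r_j)\geq2$ and $\lambda_1=(1+\lambda_0)/2$. For $0<\gamma\le1$ define
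\[\Omega(\eta)=\min\{\eta,1\}^\gamma\ \text{ if }A\equiv1,\qquad\Omega(\eta)=\Big(\frac2{2+\log_+(1/\eta)}\Big)^\gamma\ \text{ otherwise}.\]
Both functions are concave and nondecreasing. We show by downward induction that, if $\gamma$ is small, then for almost all $(x,y)$
\begin{equation}\label{induction}
|\theta_j(x)-\theta_j(y)|\le2\,\Omega\big(\lambda_1^{N-j}W_j(x,y)\big).
\end{equation}
This is trivial for $j=N$. For $j<N$, $\theta_j(x)$ is the integral of $\theta_{j+1}$ against a probability measure $\pi_x$, and by \eqref{lyap}
\[\iint W_{j+1}\,d\pi_xd\pi_y\le\lambda_0W_j+2K_0.\]
If $W_j\ge L$, the right side is at most $\lambda_1W_j$, and Jensen's inequality gives \eqref{induction}.

If $W_j<L$, then by \eqref{minor} the measures $\pi_x$ and $\pi_y$ have a common part of mass $\epsilon_j=c/A(r_j)\le1/2$. It cancels in $\theta_j(x)-\theta_j(y)$. Jensen's inequality for the remaining parts, normalized, gives
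\[|\theta_j(x)-\theta_j(y)|\le2(1-\epsilon_j)\,\Omega(B\eta),\qquad\eta=\lambda_1^{N-j}W_j,\quad B=2(1+K_0)/\lambda_1.\]
If $A\equiv1$, then $\Omega(B\eta)\le B^\gamma\Omega(\eta)$. In the other case $\eta\le L\lambda_1^{N-j}$ implies $\Omega(B\eta)\le(1+C\gamma/(N-j+1))\Omega(\eta)$, while $\epsilon_j\gtrsim1/(N-j+1)$. In both cases a small $\gamma$ closes the induction.

Finally, $V(\cdot,r_-)\le(2R'/r_-)^{1/2}$ on the set in the statement. Let $J=\lceil(2\nu)^{-1}\log(2R'/r_-)\rceil$, so that
\[N-J\ge(2\nu)^{-1}\log(\bar R(r_-)/R')-C.\]
If $J>N$ the conclusion is trivial. Otherwise \eqref{lyap} gives $S_{t(r_J),t_*}V(\cdot,r_J)\lesssim1$ on that set. By \eqref{induction} for $j=J$ and Jensen's inequality, the oscillation is at most $2\Omega(C\lambda_1^{N-J})$. This is the assertion, with a smaller $\gamma$. \qed

\section{\textbf{Proof of Theorem \ref{I}}}\label{holder}

Let $\theta$ be a weak solution and $t_*\ge t_0>0$. By \eqref{sup}, $|\theta|\lesssim1$ for $t\ge t_0/2$. All time intervals used below are shorter than $t_0/2$.

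\subsection{Discs that follow the flow}

Take $A\equiv1$. In a chart, let $G_r(Z)$ be the mean of $G(\cdot,t(r))$ over $D(Z,r/\lambda(Z))$. Let $Z(r)$ solve
\begin{equation}\label{ode}
Z'=-i\,\overline{G_r(Z)}/\lambda(Z)^2.
\end{equation}
Carath\'eodory's theorem provides a solution as long as this disc stays inside the chart and away from the vertex. In the next lemma the derivatives of $\lambda$ are Euclidean.

\begin{lemma}\label{moving}
Suppose that for each $r$ the disc $D=D(Z,5\bar R(r)/\lambda(Z))$ has the following properties. Its radius is at most $\sigma d$, where $\sigma\le1$ and $|\nabla^j\log\lambda|\lesssim d^{-j}$ on $D$ for $j=1,2$. On $D$ we have $G=H+E$, with $H$ holomorphic and $\|E\|_{BMO(D)}\lesssim\lambda(Z)$. If, for a sufficiently large constant $C$,
\begin{equation}\label{strain}
|\nabla\log\lambda(Z)|\,|Z'|+C\sigma|Z'|/d+C\lambda(Z)^{-2}\sup_D|H'|\le\frac1{2r},
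\end{equation}
then $\rho=\min\{\lambda(Z)|w-Z|,5\bar R(r)\}$, extended by $5\bar R(r)$ outside $D$, is a gauge.
\end{lemma}

\pf{Lemma \ref{moving}} We have $\lambda\asymp\lambda(Z)$ on $D$, which gives (G1). Let $v=-i\bar G/\lambda^2$, $n=(w-Z)/|w-Z|$ and $X=\nabla\log\lambda(Z)$. Then
\[\partial_r\rho-u\cdot\nabla\rho=\rho\,X\cdot Z'+\lambda(Z)\,n\cdot(v(w)-Z').\]
Let $E_r$ be the mean of $E$ over $D(Z,r/\lambda(Z))$. By the mean value property,
\[G(w)=G_r(Z)+(H(w)-H(Z))+(E(w)-E_r).\]
The first term contributes to $v(w)$ the vector
\[Z'\lambda(Z)^2/\lambda(w)^2=Z'\big(1-2X\cdot(w-Z)+O(|w-Z|^2/d^2)\big).\]
Now $X\cdot Z'-2(X\cdot n)(Z'\cdot n)\le|X||Z'|$, because the left side is the product of $X$ with a reflection of $Z'$. Hence \eqref{strain} gives (G2) with $k=C|E-E_r|/\lambda(Z)$. By the John--Nirenberg inequality, the mean of $k^6$ over $\{\rho\le R\}$ is $\lesssim(1+\log(R/r))^6$. \qed

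\begin{lemma}\label{interior}
There are $C_1,\gamma>0$ such that, with $d=\min\{d(x,P),1/2\}$,
\[\osc_{B_r(x)}\theta(\cdot,t_*)\lesssim(r/d^{C_1})^\gamma\qquad\text{for all }x\notin P,\ r>0.\]
\end{lemma}

\pf{Lemma \ref{interior}} By Lemma \ref{expansion} there is a disc about $x$, of radius at least $d^C$, on which $\lambda\asymp\lambda(x)\in[d^C,d^{-C}]$ and $G=H+E$. Here $|H|+|H'|\lesssim d^{-C}$, while the mean of $|E|$ and the $BMO$ norm of $E$ are $\lesssim\lambda(x)$. Take $r_-=Cr$, $r_+=d^{C_1}$, $\nu=1/4$ and $Z(r_-)=x$; we may assume $r_-<r_+$. While $Z(r')$ is in the concentric disc of half the radius, $|Z'|\lesssim d^{-C}\log(1/r')$. If $C_1$ is large, $Z$ stays there and the hypotheses of Lemma \ref{moving} hold, with gauge constants independent of $d$. Apply Proposition \ref{osc} with $R'=r_-$. \qed

\subsection{A vertex with a slow stream}

\begin{lemma}\label{slow}
Let $b\le1$ and let $h$ be small. If $b>0$, assume that $|c_0(t_*)|\le h^b$. Then $\osc_{D_h}\theta(\cdot,t_*)$ is $\lesssim h^\gamma$ if $b<1$, and $\lesssim(\log(1/h))^{-\gamma}$ if $b=1$.
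\end{lemma}

\pf{Lemma \ref{slow}} Take $r_-=h^{1+b}$, a small constant $r_+$, $\nu=1/4$ and $\rho=\min\{|w|^{1+b},5r_+\}$. Let $A\equiv1$ if $b<1$, and $A=\log(er_+/r)$ if $b=1$. Property (G1) is clear.

If $b>0$, then $t_*-t(r)\le r$ and Lemma \ref{time}(ii) give $|c_0(t(r))|\lesssim\fm(r^a)$. By \eqref{H}, on each dyadic annulus $h'/2\le|w|\le h'$ with $h'\ge r^a$ we then have
\[|H_{h'}|/\lambda\lesssim\fm(r^a)\,r^{-ab}\lesssim A(r).\]
If $b<0$ the left side is zero. So (G2) holds, with $k=C|E_{h'}|/\lambda$ on that annulus, by Lemma \ref{expansion}(ii). Apply Proposition \ref{osc} with $R'=r_-$. \qed

\subsection{A vertex with a fast stream}

The next lemma holds for all angles larger than $2\pi$.

\begin{lemma}\label{fast}
Let $b>0$. There are $\epsilon',\gamma>0$ such that, if $h$ is small and $|c_0(t_*)|\ge h^{\epsilon'}$, then $\osc_{D_{h^2}}\theta(\cdot,t_*)\lesssim h^\gamma$.
\end{lemma}

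\pf{Lemma \ref{fast}} Rotate the chart so that $-i\,\overline{c_0(t_*)}=c>0$. Fix $0<\alpha\le\min\{b,1/2\}$ such that $c_0$ is H\"older continuous of order $\alpha$. Note that $\fm(h)\lesssim h^\alpha$. Put $\xi=h^\epsilon$. We first choose $\epsilon$ small in terms of $b$ and $\alpha$, and then $\epsilon'$ much smaller than $\epsilon$. Let
\[R=h^{1+b},\qquad s_0=h^{1+2b}/c,\qquad\text{so that}\quad s_0/R\le h^{b/2}\le\xi.\]

\textit{Step 1: the fluid near the vertex comes from one small disc.} Use the variables $w=h\zeta$, $\zeta=x+iy$ and $t=t_*-s_0\sigma$, with $|\zeta|\le C$ and $0\le\sigma\le1$. Split $G=H_{Ch}+E_{Ch}$. By \eqref{H}, the part of $-u$ that comes from $H_{Ch}$ is the field
\begin{equation}\label{stream}
\frac{d\zeta}{d\sigma}=|\zeta|^{-2b}(1+O(\epsilon_1)),\qquad \epsilon_1=h^{\alpha/2},
\end{equation}
with a complex error term. Let $Y(x)=\int_0^x(x'^2+4\xi^2)^bdx'$, and define
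\[\Phi(\zeta,\sigma)=\chi\Big(\frac{|y|}\xi\Big)\,\chi\Big(\frac{(1-\xi)\sigma-Y(x)}\xi\Big)\,\chi\Big(\frac{(1+2b)^{-1}|\zeta|^{1+2b}-(1+\xi)\sigma}\xi\Big).\]
This function is smooth in $\zeta$, is supported in $|\zeta|\le C$, and has $C^2$ norm $\lesssim\xi^{-C}$. At $\sigma=0$ it equals $1$ on $D_{h^2}$.

We follow the three factors along \eqref{stream}, taking $\epsilon<\alpha/2$ so that $\epsilon_1=o(\xi)$. The third factor is nondecreasing. So is the second on the strip $|y|\le2\xi$, since there $Y'(x)\ge|\zeta|^{2b}$. The first varies only where $|y|\ge\xi$, and its derivative is $O(\epsilon_1\xi^{-1-2b})$. Consequently
\[\cL\Phi\le Cs_0^{-1}\epsilon_1\xi^{-C}+|\nabla\Phi|\,|E_{Ch}|/\lambda+|\Lambda\Phi|.\]
We have $|\nabla\Phi|\lesssim\xi^{-C}R^{-1}|\zeta|^{-b}$ and $|\Delta\Phi|\lesssim\xi^{-C}R^{-2}|\zeta|^{-2b}$. Fix $q$ with $2<q<2+2/b$. By Lemmas \ref{expansion}(ii) and \ref{lam}(i), the last two terms have $L^q$ norm $\lesssim\xi^{-C}R^{2/q-1}$. So \eqref{duhamel} and \eqref{nash} give, on $D_{h^2}$,
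\[S_{t_*-s_0,t_*}\Phi(\cdot,1)\ge1-C\xi^{-C}\big(\epsilon_1+(s_0/R)^{1-2/q}\big)\ge1-\xi,\]
provided $\epsilon$ is small. On the support of $\Phi(\cdot,1)$ we have $|y|\le2\xi$, $Y(x)\ge1-3\xi$ and $|\zeta|^{1+2b}\le(1+2b)(1+3\xi)$. As $Y(x)\le(x+2\xi)^{1+2b}/(1+2b)$ for $x\geq0$, this support lies in $D(Z_0,C\xi h)$, where $Z_0=((1+2b)cs_0)^{1/(1+2b)}$. Therefore
\begin{equation}\label{stage1}
\osc_{D_{h^2}}\theta(\cdot,t_*)\lesssim\xi+\osc_{D(Z_0,C\xi h)}\theta(\cdot,t_*-s_0).
\end{equation}

\textit{Step 2: diffusion acts upstream.} We apply \S\ref{decay} with initial time $t_*-s_0$ and $r_-=s_0$, so that $t(r)=t_*-r$. Put
\[\kappa=\frac b{1+2b}<\frac12,\qquad\nu=\frac\kappa2,\qquad r_+^\kappa=\xi^{1/2}c^{1-\kappa}.\]
Then $\bar R(r)=\xi^{1/2}(cr)^{1-\kappa}$. In particular $\bar R(s_0)=\xi^{1/2}R>s_0$, and $s_0<r_+\lesssim\xi$. Let $Z$ solve \eqref{ode} with $Z(s_0)=Z_0$, and split $G=H_{2|Z|}+E_{2|Z|}$.

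As long as $|Z|^{1+2b}\asymp cr$, we have $h\lesssim|Z|\lesssim\xi^{1/(1+2b)}$, and the radius $5\bar R(r)/\lambda(Z)$ is $O(\xi^{1/2}|Z|)$. By Lemma \ref{expansion}(ii) and \eqref{H},
\[|G_r(Z)-c_0(t_*)|\lesssim r^\alpha+|Z|^\alpha\log(1/h)=o(c)\qquad(h\to0),\]
if $\epsilon'$ is small enough compared with $\epsilon$. So $Z'=c|Z|^{-2b}(1+o(1))$. It follows that $\arg Z=o(1)$ and $|Z|^{1+2b}=(1+2b)cr(1+o(1))$. By continuity these relations hold on all of $[s_0,r_+]$. Thus
\[|\nabla\log\lambda(Z)|\,|Z'|=\frac{\kappa+o(1)}r,\qquad\frac{\sup|H'|}{\lambda(Z)^2}\lesssim\frac{|Z|^\alpha}{cr}=\frac{o(1)}r.\]
Since $\kappa<1/2$, condition \eqref{strain} holds with $d=|Z|$ and $\sigma\asymp\xi^{1/2}$. Proposition \ref{osc} with $R'=C\xi R$ bounds the last term of \eqref{stage1} by $C\xi^{\gamma/2}$. \qed

\subsection{Conclusion}\label{conclusion}

Let $p$ be a vertex with $0<b\le1$, and let $h$ be small. If $|c_0(t_*)|\ge h^{\epsilon'}$ we use Lemma \ref{fast}. If not, we use Lemma \ref{slow} with radius $h^{\epsilon'/b}$. For $b<0$ Lemma \ref{slow} applies directly. In each case
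\[\osc_{B_r(p)}\theta(\cdot,t_*)\lesssim\omega(r),\]
where $\omega$ is a power of $r$ if $b<1$, and a negative power of $\log(1/r)$ if $b=1$.

Now consider any small ball $B_r(x)$. If $d(x,P)\ge r^{1/(2C_1)}$, Lemma \ref{interior} bounds the oscillation by $Cr^{\gamma/2}$. Otherwise the ball lies in $B_{2r^{1/(2C_1)}}(p)$ for some vertex $p$, and the last estimate applies. This proves the stated moduli, uniformly in $t_*\ge t_0$. Together with weak continuity in time, they give joint continuity. Theorem \ref{I} is proved. \qed

\medskip
\textit{Remark:} Lemma \ref{fast} does not require $b\le1$. So on any conical surface the same argument shows that $\theta$ is continuous on $M\times J$, for every compact interval $J\subset(0,\infty)$ on which $c_0$ does not vanish at any vertex with $b>1$.

\section{\textbf{Proof of Theorem \ref{II}}}\label{jump}

In this section $b>1$ at $p$, all solutions are bounded by a fixed constant, and $w=x+iy$. If $c_0(T_*)=0$, then Lemma \ref{time}(ii) with $h^{2b}=|T_*-t|$ gives, for $t$ near $T_*$,
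\begin{equation}\label{half}
|c_0(t)|\lesssim|T_*-t|^{1/2}.
\end{equation}
We shall arrange that $c_1$ is close to $-i$. The leading part of $u$ is then the saddle $-\bar w/|w|^{2b}$, which flows in along the real axis and out along the imaginary axis.

\subsection{A zero of $c_0$ produces a jump}

The field
\[Y(\zeta)=\bar\zeta|\zeta|^{-2b}-\zeta/(2b)\]
vanishes at $\pm\zeta_0$, where $\zeta_0=(2b)^{1/(2b)}$, and its differential there is $\operatorname{diag}(-1,-1/b)$. Fix $\eta>0$ so small that
\begin{equation}\label{sink}
(\zeta-\zeta_0)\cdot Y(\zeta)\le-|\zeta-\zeta_0|^2/(2b)\qquad\text{for }|\zeta-\zeta_0|\le2\eta.
\end{equation}
One more smallness condition on $\eta$ will be imposed below.

\begin{lemma}\label{detect}
There is $\eta_0>0$, depending only on $b$ and $\eta$, such that the following holds for each $\delta>0$ and all sufficiently small $T_*$. Let $\theta$ be a weak solution with $c_0(T_*)=0$ and $|c_1+i|\le\eta_0$ on $[0,T_*]$. Suppose that $\pm\theta_0\ge\delta$ on the discs $\pm T_*^{1/(2b)}D(\zeta_0,3\eta)$. Then $\pm\theta(\cdot,T_*)\ge\delta/2$ on $\pm\ell D(\zeta_0,\eta)$ for all small $\ell>0$.
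\end{lemma}

\pf{Lemma \ref{detect}} It suffices to treat the upper sign. Put
\[s=T_*-t+\ell^{2b},\qquad\zeta=w/s^{1/(2b)},\qquad\Phi=\chi(|\zeta-\zeta_0|/\eta).\]
Split $G=H_h+E_h$ with $h=2\zeta_0s^{1/(2b)}$. By \eqref{half}, $|c_0(t)|\lesssim s^{1/2}=o(h)$ as $T_*\to0$; here we use $b>1$. The terms of $H_h$ of degree at least two are also $o(h)$. Hence, on the support of $\Phi$, the part of $-u$ that comes from $H_h$ is the field
\[\frac{d\zeta}{d\log s}=Y(\zeta)+O(\eta_0)+o(1).\]
By \eqref{sink}, $\Phi$ is nondecreasing along it if $\eta_0$ and $T_*$ are small. So $\cL\Phi\le|\nabla\Phi||E_h|/\lambda+|\Lambda\Phi|$. By Lemmas \ref{expansion}(ii) and \ref{lam}(i), the right side has $L^6$ norm $\lesssim h^{-2(1+b)/3}\asymp s^{-(1+b)/(3b)}$. Since $s\ge T_*-t$, formulas \eqref{duhamel} and \eqref{nash} give
\[S_{0,T_*}\Phi|_{t=0}\ge\Phi|_{t=T_*}-C\int_0^{T_*}\tau^{-\frac13-\frac{1+b}{3b}}d\tau=\Phi|_{t=T_*}-C'T_*^{\frac{b-1}{3b}},\]
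uniformly in $\ell$. For small $\ell$ we have $\theta_0\ge\delta$ on the support of $\Phi|_{t=0}$. Therefore $\theta(\cdot,T_*)\ge\delta-CT_*^{(b-1)/(3b)}$ on the set where $\Phi|_{t=T_*}=1$. \qed

\subsection{The data}

We take $\theta_0=F_z+\delta B+Q$, with $|z|\le1$. The first term creates the saddle, the second supplies the two values of the jump, and the third makes $c_0$ move. After $\eta$ we choose small constants $\mu$, then $\delta$ and $\kappa$, and finally $T$. Put
\[h=T^{1/(2b)},\qquad R=h^{1+b},\qquad\kappa_1=(2+2b)^{1/b-1},\qquad h_1=\sqrt{\kappa_1}\,h/2.\]
The symbol $o(\cdot)$ refers to $T\to0$.

\textit{The term $F_z$.} If $\psi$ is a cutoff of $\operatorname{Re}(z_0w+z_1w^2/2)$ near a vertex with $b>1$, then $\Lambda\psi$ is bounded by Lemma \ref{lam}(i). Its coefficients are $c_0=z_0$ and $c_1=z_1$ at that vertex, and zero at the others. So these finitely many coefficients can be prescribed freely with a bounded function. By \eqref{ck} and density, the same is true with a function in $C_c^\infty(M\setminus P)$. Choose such an $F_z$, real affine in $z$, with $c_0[F_z]=z$ and $c_1[F_z]=-i$ at $p$, and with $c_0[F_z]=1$ at all other vertices with $b>1$.

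\textit{The term $B$.} Let $B\in C_c^\infty(D_{Ch}\setminus\{0\})$ satisfy $|B|\le1$, and $B=\pm1$ on $\pm\ell D(\zeta_0,3\eta)$ for $\kappa h\le\ell\le h$.

\textit{The term $Q$.} Let $h_*=\mu h$, $r_*=h_*^{1+b}$ and $\psi_*=h_*^b\,x\,\chi(|w|/h_*)$. Then $c_0[\Lambda\psi_*]=h_*^b$. By Lemma \ref{lam}(i) and $K\asymp d^{-3}$,
\[|\Lambda\psi_*|\lesssim(1+d(\cdot,p)/r_*)^{-3}.\]
Let $\Sigma$ be the union of the discs $\pm\ell D(\zeta_0,3\eta)$ over $\ell>0$. Restrict $\Lambda\psi_*$ to $D_{h_1}\setminus\bar\Sigma$. By \eqref{ck}, removing $\Sigma$ changes $c_0$ by $O(\eta^{(1-a)/2}h_*^b)$, and removing the exterior of $D_{h_1}$ changes it by $O(\mu^{3(1+b)}h^b)$. Take $\eta$ and $\mu$ small, and approximate the restriction boundedly in $L^2$. We obtain $Q\in C_c^\infty(D_{h_1}\setminus\bar\Sigma)$ with
\begin{equation}\label{Q}
|Q|\lesssim1,\qquad\|Q\|_2\lesssim r_*,\qquad|c_0[Q]-h_*^b|\le h_*^b/20.
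\end{equation}

The sup norm of $\theta_0$ is bounded independently of $\mu$, $\delta$, $\kappa$ and $T$. In part (b) we also allow an added perturbation of sup norm at most $T$. By \eqref{ck} and Lemma \ref{time}(i), every weak solution with such a datum satisfies
\begin{equation}\label{c1}
c_0(t)=z+o(1),\qquad c_1(t)=-i+o(1)\qquad(0\le t\le T).
\end{equation}
Likewise $c_0=1+o(1)$ at the other vertices with $b>1$.

\begin{lemma}\label{motion}
Let $\theta$ be a weak solution with such a datum, and suppose that $c_0(0)$ or $c_0(T)$ is $O(h^b)$. Then
\[|c_0(0)-c_0(T)-h_*^b|\le h_*^b/5.\]
\end{lemma}

\pf{Lemma \ref{motion}} By Lemma \ref{time}(ii), $c_0=O(h^b)$ on $[0,T]$. Let $S=S_{0,T}$ be the operator associated with the velocity of $\theta$. We treat the pieces of the datum separately.

Since $u$ is bounded in $L^6$ on the support of $F_z$, formulas \eqref{duhamel} and \eqref{nash} give
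\begin{equation}\label{F}
\|S_{0,t}F_z-F_z\|_\infty\lesssim t^{2/3}.
\end{equation}
So $F_z$ contributes $O(T^{2/3})=o(h^b)$ to $c_0(0)-c_0(T)$. The perturbation contributes $O(T)$. By \eqref{ck}, $\delta B$ contributes $O(\delta h^b)$. In view of \eqref{Q}, it remains to show that
\begin{equation}\label{SQ}
|c_0[SQ]|\le C\mu^{1+b}h^b+o(h^b).
\end{equation}

Write $w=h\zeta$, $t=T\sigma$ and $N=(\operatorname{Im}\zeta)^2-(\operatorname{Re}\zeta)^2$. Along the model flow $d\zeta/d\sigma=-\bar\zeta|\zeta|^{-2b}$ we have $\frac d{d\sigma}|\zeta|^{2b}\le2b$. Also $\frac d{d\sigma}N=2|\zeta|^{2-2b}$, which is at least $2\kappa_1$ where $|\zeta|^{2b}\le2+2b$. Hence
\[\Phi=\chi\big(|\zeta|^{2b}-2b\sigma\big)\,\chi\big(4(2\kappa_1\sigma-N)/\kappa_1\big)\]
is nondecreasing along that flow for $0\le\sigma\le1$. On $D_{h_1}$ it equals $1$ at $\sigma=0$ and vanishes at $\sigma=1$. Moreover $\|\nabla\Phi\|_2\lesssim1$.

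The model flow corresponds to $G=-iwe^{2\varphi}$. By Lemma \ref{expansion}, \eqref{c1} and $c_0=O(h^b)$,
\[\|G+iwe^{2\varphi}\|_{L^2(D_{Ch},dxdy)}=o(h^2).\]
Let $f(t)=S_{0,t}|Q|$, so that $0\le f\lesssim1$ and $\|f\|_2\lesssim R$. Testing its equation with $\Phi$ gives
\[\int f\Phi\,\Big|_0^T=\int_0^T\!\!\int f(\partial_t\Phi+u\cdot\nabla\Phi-\Lambda\Phi)\ge-T\,o(h^2)-CTR=-o(R^2).\]
Since $\int f$ is conserved, $\int_{D_{h_1}}f(T)=o(R^2)$. As $|SQ|\le f(T)\lesssim1$, we get $\|SQ\|_{L^2(D_{h_1})}=o(R)$. By the second bound in \eqref{ck}, the part of $SQ$ inside $D_{h_1}$ contributes $o(h^b)$ to $c_0[SQ]$. By the first bound, the rest contributes at most $CR^{-a}r_*=C\mu^{1+b}h^b$. This proves \eqref{SQ}. \qed

\subsection{End of the proof}

For part (a), let $\theta^n_z$ be the approximate solutions of \S\ref{debiles} with datum $F_z+\delta B+Q$. They solve linear equations with admissible drifts that are uniformly bounded in $L^\infty_tL^2$. By Lemma \ref{time}(i), $|c_0[\theta^n_z(T)]-z|\le1/2$ if $T$ is small, uniformly in $n$ and $z$. The map $z\mapsto c_0[\theta_z^n(T)]$ is continuous, by Proposition \ref{weak} and Lemma \ref{expansion}(i). By Brouwer's theorem it vanishes at some $z_n$ in the unit disc. Along a subsequence $z_n\to z$, and $\theta^n_{z_n}$ converges to a weak solution $\theta$ with datum $F_z+\delta B+Q$ and $c_0(T)=0$.

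The datum equals $\pm\delta$ on $\pm hD(\zeta_0,3\eta)$. By \eqref{c1} and Lemma \ref{detect}, $\theta(\cdot,T)$ has a jump at $p$. By Lemma \ref{motion}, $c_0(0)\ne0$ at $p$. So there is $T_1\in(0,T)$ such that on $[0,T_1]$ the coefficient $c_0$ vanishes at no vertex with $b>1$. By the remark in \S\ref{conclusion}, $\theta$ is continuous on $M\times(0,T_1]$. The argument for \eqref{F}, applied to $\theta_0$, shows that $\theta(t)\to\theta_0$ uniformly as $t\to0$. This proves (a).

For part (b), choose the chart so that the involution is $w\mapsto-\bar w$. For odd functions $c_0$ is real. Take $z=-h_*^b/2$, replace $F_z$ by its odd part, and choose $B$ and $Q$ odd. This does not change $c_0[F_z]$ or $c_1[F_z]$ at $p$. Let $\theta$ be any odd weak solution whose datum is within $T$ of $F_z+\delta B+Q$ in $L^\infty$. If $\delta$ and $T$ are small, \eqref{Q} gives
\[h_*^b/4\le c_0(0)\le3h_*^b/4.\]
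By Lemma \ref{motion}, $c_0(T)<0$. So $c_0(T_*)=0$ for some $T_*\in(0,T)$. By \eqref{half}, $T_*^{1/2}\gtrsim h_*^b$. Thus $\kappa h\le T_*^{1/(2b)}\le h$ if $\kappa$ is a small multiple of $\mu$. Therefore $\pm\theta(\cdot,0)\ge\delta/2$ on $\pm T_*^{1/(2b)}D(\zeta_0,3\eta)$, and Lemma \ref{detect} gives a jump at time $T_*$. \qed

\section{\textbf{Appendix: global weak solutions}}\label{debiles}

Given $\theta_0\in L^2$ and $n\ge1$, define $u^n=0$ on $[0,1/n]$ and
\[u^n(t)=\nabla^\perp\Lambda^{-1}\theta^n(t-1/n)\quad\text{for }t>1/n,\]
where $\theta^n$ solves the linear equation with drift $u^n$ and datum $\theta_0$. Proposition \ref{linear} defines $\theta^n$ successively on intervals of length $1/n$, and each $u^n$ is admissible.

\begin{proposition}\label{weak}
For fixed $n$ and $t$, the map $\theta_0\mapsto\theta^n(t)$ is continuous from $L^2$ to $L^2$ with its weak topology. If the data of $\theta^n$ converge in $L^2$ to $\theta_0$ as $n\to\infty$, then a subsequence converges, weakly in $L^2$ at every time, to a weak solution of \eqref{sqg} with datum $\theta_0$. If the data are odd under an orientation reversing isometric involution, so is this solution.
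\end{proposition}

\pf{Proposition \ref{weak}} The energy inequality bounds $\theta^n$ in $L^\infty_tL^2\cap L^2_tH^{1/2}$ and $u^n$ in $L^\infty_tL^2$. For $\phi\in C_c^\infty(M\setminus P)$, the functions $t\mapsto\int\theta^n\phi$ are then uniformly Lipschitz. So a subsequence converges weakly in $L^2$, locally uniformly in time. Since $H^{1/2}$ embeds compactly in $L^2$, it also converges strongly in $L^2_tL^2$ on bounded intervals. The drifts therefore converge in $L^2_tL^2$ to the velocity of the limit, and we may pass to the limit in the equation.

For fixed $n$ and converging data, the same argument applies on each interval of length $1/n$ in turn. Uniqueness in Proposition \ref{linear} identifies the limit, which proves the continuity. Finally, the velocity of an odd function is invariant under the involution, so uniqueness also shows that each $\theta^n$ is odd. \qed

\end{document}
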